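\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\T}{\mathbb T_L}
\newcommand{\n}{\mathbf n}
\newcommand{\ez}{\mathbf e_3}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\ar}{ar}

\begin{document}

\title[Traveling waves for the Landau--Lifshitz equation]
{Traveling waves for the easy-plane Landau--Lifshitz equation in $\R^2$ at every subsonic speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider traveling waves $m(x-ct,y)$ of the Landau--Lifshitz equation
\[
\partial_t m+m\times\bigl(\Delta m-(m_3-h)\ez\bigr)=0,\qquad m(\cdot,t):\R^2\to\Sp,
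\]
where $|h|<1$. We prove that a smooth nonconstant wave of finite energy exists for every speed $0<|c|<\sqrt{1-h^2}$. For $h=0$, existence in this range was predicted numerically by Papanicolaou and Spathis, and was proved for small speeds by Lin and Wei.

As $c\to0$, the energy of our waves tends to $8\pi$ and concentrates in two harmonic spheres of opposite degrees. For small speeds they are therefore different from the known vortex pairs. The proof treats a dilation parameter as an extra unknown. The resulting Pohozaev identity, at a level below the energy of a harmonic sphere, controls both bubbling and the total energy.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

The subject of this paper is the equation
\begin{equation}\label{TW}
-\Delta m=|\nabla m|^2m-(m_3-h)(\ez-m_3m)+c\,m\times m_x\quad\text{in }\R^2
\end{equation}
for maps $m=(m_1,m_2,m_3)$ of $(x,y)\in\R^2$ into the unit sphere $\Sp$, where $\ez=(0,0,1)$. We look for nonconstant solutions with finite energy
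\[
E(m)=\frac12\int_{\R^2}|\nabla m|^2+(m_3-h)^2 .
\]
The parameters are assumed to satisfy
\[
(H)\qquad |h|<1,\qquad 0<|c|<c_h:=\sqrt{1-h^2}.
\]
Since $x\mapsto-x$ changes the sign of $c$, we take $c>0$.

Solutions of \eqref{TW} are the profiles of traveling waves $m(x-ct,y)$ of
\begin{equation}\label{LL}
\partial_t m+m\times\bigl(\Delta m-(m_3-h)\ez\bigr)=0 .
\end{equation}
This is the Landau--Lifshitz equation for the magnetization of a ferromagnetic film with an easy plane, in a perpendicular field $h$. The classical case is $h=0$. The states of zero energy form the circle $\{m_3=h\}$. Small oscillations about them obey $\omega^2=|\xi|^4+c_h^2|\xi|^2$, so $c_h$ is the speed of sound and $(H)$ is the whole subsonic range. There is no nonconstant solution of finite energy for $c=0$, by the Pohozaev identity.

N. Papanicolaou and P. N. Spathis \cite{ps} studied \eqref{TW} with $h=0$ by numerical and formal methods in 1999. They found solitary waves for all $0<c<1$, which become pairs of distant vortices as $c\to0$.

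F. Lin and J. Wei \cite{lw} constructed such vortex pairs for $h=0$ and sufficiently small $c$ by a perturbation argument. The two vortices are at a distance of order $1/c$, and the energy diverges as $c\to0$.

A. de Laire \cite{dl} proved, for $h=0$, that finite energy solutions are smooth, described their behavior at infinity in the subsonic range, and showed that nonconstant waves with $0<c\le1$ cannot have arbitrarily small energy. See also his survey \cite{dl2}. As far as we know, existence has remained open outside the regime of small speeds.

More is known for the Gross--Pitaevskii equation, which has a dispersion relation of the same form. M. Mari\c s \cite{ma} obtained traveling waves of every subsonic speed in dimension at least three. J. Bellazzini and D. Ruiz \cite{br} obtained almost every subsonic speed in the plane, and brought Morse index bounds and one-dimensional limits into the problem. Recently C. Gui, S. Lai, G. Qin and J. Wei \cite{glqw} reached every subsonic speed in the plane, by bounding the energy in terms of the action and the Morse index. These results do not apply to \eqref{TW}. The planar Gross--Pitaevskii equation is subcritical, whereas the principal part of \eqref{TW} is the conformally invariant harmonic map equation.

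We prove the following two theorems.

\begin{theorem}\label{thm1}
Let $(H)$ hold. Then \eqref{TW} has a nonconstant solution $m_c\in C^\infty(\R^2,\Sp)$ such that
\[
E(m_c)<\infty,\qquad m_c(x,-y)=m_c(x,y),\qquad \int_{\R^2}|\partial_ym_c|^2<8\pi .
\]
\end{theorem}

\begin{theorem}\label{thm2}
Fix $|h|<1$. The solutions constructed in Theorem~\ref{thm1} have the following properties.\\
$(i)$ $E(m_c)\to8\pi$ as $c\to0$.\\
$(ii)$ If $c_j\to0$, then along a subsequence there are $z_j=(x_j,y_j)$ and $r_j\to0$, with $|y_j|/r_j\to\infty$, such that $m_{c_j}(z_j+r_j\,\cdot)$ converges in $C^1_{\rm loc}(\R^2)$ to a harmonic map of energy $4\pi$ and degree $\pm1$. At the points $(x_j,-y_j)$ the limit has the opposite degree.
\end{theorem}

Thus, for $h=0$ and small $c$, there are at least two waves with different energies: the vortex pair of \cite{lw} and the skyrmion--antiskyrmion pair of Theorem~\ref{thm2}. We do not decide whether $m_c$ is the wave computed in \cite{ps} for larger $c$, and we do not treat $c\ge c_h$.

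There are two obstacles. (i) The problem is critical. A harmonic sphere can split off at the cost of $4\pi$ in energy. The momentum is built from areas on $\Sp$, which are defined only modulo $4\pi$, and such a sphere changes them. (ii) A bound on the action does not by itself bound the energy.

Our starting point is the treatment of the critical Schr\"odinger--Poisson equation by Y. He and G. Li \cite{hl}, who face the same two kinds of obstacle. Following \cite{hit} (see also \cite{j}), they add a dilation parameter to the unknowns. Their approximate solutions then carry a Pohozaev identity, which turns the critical level into an a priori bound. They combine this with an estimate that puts the level below the energy of a bubble. Estimates of this kind go back to \cite{bn}; for maps into spheres, see \cite{bc,me}.

Here the useful dilations act on $y$ alone. We work on a cylinder of circumference $L$ and free height $T$, and regard $m$ as a path of loops $m(\cdot,y)$. We minimize an action over paths that join a constant to a loop of negative one-dimensional action. This adapts the energy constrained method of F. Alessio and P. Montecchiari \cite{am}. The height is controlled by M. Struwe's monotonicity argument \cite{st}. We show that the minimum $d$ is less than $4\pi$, and the dilations give
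\[
\int|m_y|^2=d<4\pi .
\]
A harmonic sphere uses at least $4\pi$ of this integral, so none can form as $L\to\infty$. The same bound shows that, outside a bounded number of discs, $m$ is close to stable solutions depending only on $x$, as in \cite{br}. These take their values in a band of $\Sp$ where the action is coercive. From this we derive a bound on the energy, Proposition~\ref{energy}, which plays the role of the estimate in \cite{glqw}.

Section 2 collects the tools and treats stable one-dimensional solutions. The problem on a cylinder is solved in Section 3. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections 4 and 5.

\section{Preliminaries}

We fix $h$, put $\n=(c_h,0,h)$, and write $v=m_3$ and $q=q(m)=m\cdot(m_x\times m_y)$. Away from the poles we use locally
\[
m=(\cos\phi\cos\theta,\cos\phi\sin\theta,\sin\phi).
\]
Then $q=\theta_xv_y-\theta_yv_x$, and \eqref{TW} becomes
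\begin{equation}\label{polar}
\operatorname{div}\bigl((1-v^2)\nabla\theta\bigr)=c\,v_x,\qquad
-\Delta\phi+\cos\phi\,\bigl(v-h-v|\nabla\theta|^2-c\,\theta_x\bigr)=0 .
\end{equation}
The Lagrangian of this system is $\frac12|\nabla m|^2+\frac12(v-h)^2-c(v-h)\theta_x$.

Let $\T=\R/L\Z$ and $\Sigma_T=\T\times(0,T)$, and let $\|\cdot\|_p$ be the norm of $L^p(\T)$. We will use
\begin{equation}\label{GN}
\|f\|_\infty^2\le L^{-1}\|f\|_2^2+2\|f\|_2\|f'\|_2 .
\end{equation}

A loop $\gamma\in H^1(\T,\Sp)$ has finite length, so it omits some point of $\Sp$. Let $\alpha$ be a primitive of the area form $dv\wedge d\theta$ on the complement of that point, and set
\[
\ar(\gamma)=\int_{\T}\gamma^*\alpha\in\R/4\pi\Z .
\]

\begin{lemma}\label{area}
(i) The map $\ar$ is well defined and sequentially continuous for weak convergence in $H^1$. If $\gamma$ omits both poles and $\int\theta_x=2\pi w$, then
\[
\ar(\gamma)\equiv\int_{\T}(v-h)\theta_x+2\pi(h-1)w\pmod{4\pi}.
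\]
(ii) If $m\in H^1(\Sigma_T,\Sp)$, $m(\cdot,0)=\n$ and $m(\cdot,T)\in H^1(\T)$, then $\int_{\Sigma_T}q\equiv\ar(m(\cdot,T))$ modulo $4\pi$.
\end{lemma}

\begin{proof}
On a compact surface, smooth maps into $\Sp$ are dense among $H^1$ maps \cite{su}. Hence $\int q\in4\pi\Z$ for an $H^1$ map on a cylinder which is constant on each end. Contracting $\gamma$ linearly in the stereographic chart that misses the omitted point gives an $H^1$ map on a cylinder with $\int q=-\int\gamma^*\alpha$. Gluing two such contractions shows that $\ar$ is well defined. Gluing one to $m$ proves (ii).

Weak convergence in $H^1(\T)$ implies uniform convergence, so a single $\alpha$ can be used along the sequence, and continuity follows. The formula in (i) comes from $\alpha=(v-1)d\theta$.
\end{proof}

\begin{lemma}\label{reg}
Let $\Omega\subset\R^2$ be open, and let $m\in H^1(\Omega,\Sp)$ be a weak solution of $-\Delta m=|\nabla m|^2m+f$, where $f\cdot m=0$ and $|f|\le C(1+|\nabla m|)$.\\
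(i) We have $m\in W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$. Weak solutions of \eqref{TW} are real analytic.\\
(ii) Suppose that $\Omega$ is an upper half disc and $m=\n$ on $\{y=0\}$. Let $\mathcal R\xi=2(\xi\cdot\n)\n-\xi$, and extend $m$ and $f$ to $y<0$ by $\mathcal Rm(x,-y)$ and $\mathcal Rf(x,-y)$. Then the equation holds in the whole disc.
\end{lemma}

\begin{proof}
(i) We use \cite[Theorem 1.1]{sht}: if $u\in H^1$ solves $-\Delta u=B\cdot\nabla u+f$ in a disc, where $B$ is an antisymmetric matrix of $L^2$ vector fields and $f\in L^p$ with $1<p<2$, then $u\in W^{2,p}_{\rm loc}$. This applies with $B_{ij}=m_i\nabla m_j-m_j\nabla m_i$. Thus $\nabla m\in L^p_{\rm loc}$ for all $p<\infty$, and linear theory gives the first claim. Solutions of \eqref{TW} are then smooth by Schauder estimates, and analytic by \cite{mo}.

(ii) For test fields parallel to $m$ the weak formulation is an identity. Testing in the disc with a tangent field $\xi\in H^1\cap L^\infty$ is the same as testing in the half disc with $\xi(x,y)+\mathcal R\xi(x,-y)$. This field has trace $2(\xi\cdot\n)\n=0$ on $\{y=0\}$, so it is admissible.
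\end{proof}

\begin{lemma}[\cite{sau,el}]\label{spheres}
A harmonic map $U:\R^2\to\Sp$ with finite Dirichlet integral extends smoothly to the Riemann sphere, and
$\frac12\int|\nabla U|^2=\bigl|\int q(U)\bigr|=4\pi|\deg U|$.
\end{lemma}

A solution of \eqref{TW} is called \emph{stable} in an open set if the second variation
\begin{equation}\label{Q}
Q_m(\xi)=\int|\nabla\xi|^2-\bigl(|\nabla m|^2+v(v-h)\bigr)|\xi|^2+\xi_3^2-c\,(m\times\xi_x)\cdot\xi
\end{equation}
is nonnegative for all Lipschitz fields $\xi$ with compact support in that set and $\xi\cdot m=0$. Stability passes to $C^1_{\rm loc}$ limits, as one sees by projecting $\xi$ onto the tangent planes. If $m$ depends only on $x$ and is stable in a half plane $\{y<y_0\}$, then the corresponding form on $\R$ is nonnegative. Indeed, one can test with $\xi(x)\zeta(y)$ where $\int\zeta'^2/\int\zeta^2$ is arbitrarily small.

For $i\ge0$ and $t\in[-1,1]$, put
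\[
g_i(t)=1-t^2-i\,t(t-h).
\]

\begin{lemma}\label{band}
Let $0\le c\le c_0<c_h$. If $0\le i<j$ and $g_j(t)\ge c^2$, then $g_i(t)>c^2$. There is $\kappa=\kappa(h,c_0)\in(0,1)$ such that $g_2(t)\ge c^2$ implies
\[
g_i(t)a^2-2cab+b^2\ge\kappa(a^2+b^2)\qquad\text{for }a,b\in\R,\ i=0,1 .
\]
\end{lemma}

\begin{proof}
If $t(t-h)>0$, then $g_i(t)>g_j(t)$. Otherwise $|t|\le|h|$ and $g_i(t)\ge1-h^2>c^2$. So both quadratic forms are positive definite on the compact set of pairs $(t,c)$ under consideration.
\end{proof}

\begin{lemma}\label{oneD}
Let $0\le c<c_h$, and let $u=u(x)$ be a solution of \eqref{TW} which is stable on $\R$. Then $g_4(u_3)\ge c^2$ everywhere.
\end{lemma}

\begin{proof}
Write $v=u_3$. The quantity $|u'|^2-(v-h)^2$ is constant, so $u'$ is bounded.

\textbf{Step 1}: \emph{If a linear combination $\xi$ of $u'$ and $\ez\times u$ vanishes at a point $x_0$, then $\xi\equiv0$.}

By translation and rotation invariance, $\xi$ is a bounded solution of the linearized equation. Let $\zeta_R$ be a cut-off function equal to $1$ on $[-R,R]$, supported in $[-2R,2R]$, with $|\zeta_R'|\le2/R$. Put $\xi_R=\mathbf 1_{\{x>x_0\}}\zeta_R\xi$. Testing the linearized equation with $\zeta_R\xi_R$ gives
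\[
Q_u(\xi_R)=\int_{x_0}^\infty\zeta_R'^2|\xi|^2\to0 .
\]
For a fixed tangent test field $\eta$ and large $R$, integration by parts gives $Q_u(\xi_R,\eta)=-\xi'(x_0)\cdot\eta(x_0)$. This must vanish, by the Cauchy--Schwarz inequality for $Q_u\ge0$. Since $\xi'(x_0)$ is tangent, $\xi'(x_0)=0$. Hence $\xi\equiv0$.

\textbf{Step 2}: \emph{Reduction to constant $v$.}

If $u$ meets a pole, Step 1 applied to $\ez\times u$ gives $u\equiv\pm\ez$. This solution is unstable, because $Q_u((\zeta,0,0))=\int\zeta'^2-(1\mp h)\zeta^2$. So $u$ omits the poles.

If $v'(x_0)=0$, then $u'=k\,\ez\times u$ at $x_0$ for some $k\in\R$. By Step 1 this holds everywhere, so $v$ is constant and $\theta'=k$. If $v'$ has no zero, then $v$ is monotone, and translates of $u$ toward $\pm\infty$ subconverge to stable solutions with constant third components $v(\pm\infty)$. As $g_4$ is concave, it suffices to treat constant $v$.

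\textbf{Step 3}: Let $v$ be constant and $\theta'=k$. By \eqref{polar}, $v-h=vk^2+ck$. For variations $(a,b)$ of $(v,\theta)$, stability reads
\[
\int\frac{a'^2}{1-v^2}+(1-k^2)a^2-2(2vk+c)ab'+(1-v^2)b'^2\ge0 .
\]
Take $a=\zeta'(x/R)$ and $b=tR\zeta(x/R)$, with $\zeta\in C_c^\infty(\R)$ and $t\in\R$, and let $R\to\infty$. The resulting quadratic polynomial in $t$ is nonnegative. Therefore
\[
1-v^2\ge(1-k^2)(1-v^2)\ge(2vk+c)^2=c^2+4v(v-h).\qedhere
\]
\end{proof}

\section{The approximating problem}

In this section $c\in(0,c_h)$ is fixed. Let $\eps>0$, and let $m\in H^1(\Sigma_T,\Sp)$ satisfy $m(\cdot,0)=\n$. The map $y\mapsto m(\cdot,y)$ is continuous from $[0,T]$ into $L^2(\T)$. Define
\[
K(y)=\frac12\|m_y(\cdot,y)\|_2^2,\qquad
e(y)=\frac12\int_{\T}|m_x|^2+(v-h)^2\,dx,\qquad
A(y)=\int_{\Sigma_y}q,
\]
where $e(y)=\infty$ if $m(\cdot,y)\notin H^1(\T)$, and
\[
V(y)=e(y)-cA(y)+\eps,\qquad \E(y)=\int_0^y(K+e).
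\]
We add a subscript when the map has to be specified. The function $A$ is continuous, $e$ and $V$ are lower semicontinuous, and $V(0)=\eps$.

We call the pair $(T,m)$ \emph{admissible} if $V(T)\le0$, and we set
\[
J_\eps(T,m)=\int_0^T(K+V^+)\,dy,\qquad
d_L(\eps)=\inf\{J_\eps(T,m):\ T>0,\ (T,m)\text{ admissible}\}.
\]
Since $|q|\le\frac12|\nabla m|^2$, we have $|A'|\le\E'$ and $|A|\le\E$. As $c<1$, it follows that
\begin{equation}\label{gron}
|A'|\le\E'\le K+V^++\E,\qquad\text{and hence}\qquad \E(T)\le\exp(T)\,J_\eps(T,m).
\end{equation}

We first place the level below the energy of a harmonic sphere.

\begin{lemma}\label{level}
There are $d_*<4\pi$ and $\eps_0>0$, depending only on $c$ and $h$, such that $d_L(\eps)\le d_*$ for all $L>2$ and $0<\eps\le\eps_0$.
\end{lemma}

\begin{proof}
Let $(r,\varphi)$ be polar coordinates in $\R^2$. Let $\zeta(r)$ be smooth and nonincreasing, with $\zeta=1$ for $r\le1/2$ and $\zeta=0$ for $r\ge1$. For small $\lambda>0$, put
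\[
W=\n\cos\Theta+(\mathbf a\cos\varphi+\mathbf b\sin\varphi)\sin\Theta,\qquad
\Theta=2\zeta(r)\arctan(\lambda/r).
\]
Here $\mathbf a,\mathbf b$ is an orthonormal basis of $\n^\perp$, oriented so that $q(W)=-r^{-1}\Theta'\sin\Theta\ge0$. Then $\int q(W)=4\pi$, $W=\n$ for $r\ge1$, and
\[
\tfrac12|\nabla W|^2=\frac{4\lambda^2}{(\lambda^2+r^2)^2}\ \text{ for }r\le\tfrac12,\qquad
|\nabla W|\le\frac{C\lambda}{r^2},\qquad |W-\n|\le\frac{C\lambda}{\lambda+r}.
\]
In particular, $E(W)\le4\pi+C\lambda^2|\log\lambda|$.

Restrict $W$ to $|x|\le L/2$, $-1\le y\le\sqrt\lambda$, and view it, after a translation, as a map on $\Sigma_T$ with $T=1+\sqrt\lambda$. We have $A\ge0$ at all heights. On the last loop, $A\ge2\pi$ and $e\le C\lambda^2(\sqrt\lambda)^{-3}=C\sqrt\lambda$. So the pair is admissible if $\lambda$ is small and $\eps\le\pi c$.

The discarded region contains the disc of radius $\sqrt\lambda$ centered at $(0,2\sqrt\lambda)$, which carries energy at least $\lambda/C$. Since $V^+\le e+\eps$,
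\[
d_L(\eps)\le4\pi+C\lambda^2|\log\lambda|-\lambda/C+2\eps .
\]
Fix first $\lambda$ and then $\eps_0$ small enough.
\end{proof}

\begin{proposition}\label{attained}
For every large $L$ there is $\eps\in(0,8\pi/L)$ such that $d_L(\eps)\le d_*$ is attained by a pair $(T,m)$ with $T\le L$ and $V>0$ on $[0,T)$.
\end{proposition}

\begin{proof}
\textbf{Step 1}: \emph{A minimizing sequence of bounded height.}

Let $\eps<\eps'$, and let $(T,m)$ be admissible for $\eps'$. By lower semicontinuity there is a first height $\tau>0$ at which $e-cA\le-\eps$. Then $(\tau,m)$ is admissible for $\eps$, and
\begin{equation}\label{stop}
J_\eps(\tau,m)+(\eps'-\eps)\tau\le J_{\eps'}(T,m).
\end{equation}
Thus $d_L$ is nondecreasing. If $8\pi/L\le\eps_0$, it maps $(0,8\pi/L)$ into $[0,d_*]$. So there is a point $\eps$ of this interval at which $d_L'(\eps)$ exists and is at most $L/2$. Put $d=d_L(\eps)$.

Apply \eqref{stop} with $\eps'\downarrow\eps$ to pairs satisfying $J_{\eps'}\le d_L(\eps')+(\eps'-\eps)^2$. This gives a minimizing sequence $(\tau_n,m_n)$ for $d$ with $\tau_n\le L/2+o(1)$. Extend $m_n$ by $m_n(\cdot,\tau_n)$ for $\tau_n\le y\le L$. This changes neither $J_\eps$ nor admissibility, so we may assume that all heights equal $L$.

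\textbf{Step 2}: \emph{No area is lost in the limit.}

By \eqref{gron}, $m_n$ is bounded in $H^1(\Sigma_L)$ and $A_n$ is bounded in $BV(0,L)$. Along a subsequence, $m_n\rightharpoonup m$ in $H^1$, and for every $y$ we have $m_n(\cdot,y)\to m(\cdot,y)$ in $L^2$ and $A_n(y)\to A_\infty(y)$. Let
\[
Y=\{y\in[0,L]:\ \liminf e_n(y)<\infty\}.
\]
This set has full measure by Fatou's lemma. It contains $0$, and it contains $L$ because $e_n(L)\le cA_n(L)$. By Lemma~\ref{area}, the function $B=A_\infty-A_m$ maps $Y$ into $4\pi\Z$. By \eqref{gron},
\[
|B(y)-B(y')|\le d+C|y-y'|+|A_m(y)-A_m(y')| .
\]
Since $d<4\pi$, the right side is less than $4\pi$ whenever $|y-y'|$ is small enough. As $Y$ is dense and $B(0)=0$, we get $B=0$ on $Y$.

Consequently $V_m\le\liminf V_n$ on $Y$. So $(L,m)$ is admissible, and it is a minimizer by Fatou's lemma and weak lower semicontinuity. Finally, restrict $m$ to $\Sigma_T$, where $T$ is the first height at which $V_m\le0$.
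\end{proof}

\begin{proposition}\label{cyl}
The minimizer $m$ is smooth on $\overline{\Sigma_T}$, and it is a stable solution of \eqref{TW} in $\Sigma_T$. Moreover, $m_y(\cdot,T)=0$ and
\begin{equation}\label{poh}
K=V\ \text{ on }[0,T],\qquad \int_{\Sigma_T}|m_y|^2=d_L(\eps),\qquad \|m_y(\cdot,0)\|_2^2=2\eps .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1}: \emph{The equation and stability.}

Let $\xi\in C_c^\infty(\Sigma_T,\R^3)$ and $m^s=(m+s\xi)/|m+s\xi|$. For small $s$ and almost every $y$,
\[
A_{m^s}(y)-A_m(y)=\int_0^s\int_{\T}(m^\sigma\times m^\sigma_x)\cdot\partial_\sigma m^\sigma\,dx\,d\sigma .
\]
This is Stokes' formula for smooth maps, and it extends to $H^1$ maps by density. In particular, $A(T)$ is unchanged and $(T,m^s)$ is admissible.

On a compact interval of heights containing the support of $\xi$, the lower semicontinuous function $V_m$ has a positive lower bound. There, almost everywhere,
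\[
|V_{m^s}-V_m|\le C|s|(1+e_m)\le C'|s|V_m .
\]
So for small $s$ the positive part can be dropped in $J_\eps(T,m^s)$. The first variation gives \eqref{TW} weakly. By Lemma~\ref{reg} and Schauder estimates, $m$ is smooth on $\T\times[0,T)$. For tangent $\xi$, the second variation is \eqref{Q}, so $m$ is stable.

\textbf{Step 2}: \emph{Dilations.}

For $\zeta\in L^\infty(0,T)$, change the height variable by $d\tilde y=(1+s\zeta(y))\,dy$. The new pair is admissible, and its action is
\[
\int_0^T\frac{K}{1+s\zeta}+(1+s\zeta)V\,dy .
\]
Differentiating at $s=0$, we get $K=V$ on $[0,T)$.

\textbf{Step 3}: \emph{We have $b:=\liminf_{y\uparrow T}V(y)=0$.}

Suppose that $b>0$. Choose $y_j\uparrow T$ with $V(y_j)\le(1+o(1))\inf_{[y_j,T)}V$. If $b<\infty$, it suffices that $V(y_j)\to b$. If $b=\infty$, take a minimum point of $V$ on $[T-1/j,T)$. Put
\[
\tau_j=T-y_j,\qquad I_j=\int_{y_j}^TV=\int_{y_j}^TK .
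\]
Then $I_j\to0$, $\tau_j\le CI_j$ and $\tau_jV(y_j)\le(1+o(1))I_j$. The loops $\gamma_0=m(\cdot,y_j)$ and $\gamma_1=m(\cdot,T)$ satisfy
\begin{equation}\label{ends}
\|\gamma_1-\gamma_0\|_2^2\le2\tau_jI_j,\qquad
\|\gamma_0'\|_2^2+\|\gamma_1'\|_2^2\le2V(y_j)+C\le CI_j/\tau_j .
\end{equation}
By \eqref{GN}, $\|\gamma_1-\gamma_0\|_\infty\to0$. Replace $m$ above the height $y_j$ by
\[
\tilde m(\cdot,y_j+s\tau_j)=\frac{(1-s)\gamma_0+s\gamma_1}{|(1-s)\gamma_0+s\gamma_1|},\qquad0\le s\le1 .
\]
The denominator tends to $1$ uniformly. By \eqref{ends}, the integral of $|q(\tilde m)|$ over the new part is $O(I_j)$. Hence $A_{\tilde m}=A_m(T)+o(1)$ on $[y_j,T]$. By Lemma~\ref{area}(ii), $A_{\tilde m}(T)=A_m(T)$ for large $j$, so $(T,\tilde m)$ is admissible.

Using convexity and $V(T)\le0$, we obtain
\[
V_{\tilde m}^+(y_j+s\tau_j)\le(1-s)V(y_j)+o(1)\bigl(1+V(y_j)\bigr),\qquad
\int_{y_j}^TK_{\tilde m}\le(1+o(1))I_j .
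\]
Minimality now gives $2I_j\le(\frac32+o(1))I_j$, which is false.

\textbf{Step 4}: By Steps 2 and 3, $\|m_y(\cdot,y_j)\|_2\to0$ for some $y_j\uparrow T$. Integrating by parts on $\Sigma_{y_j}$, we see that $m$ satisfies the Neumann condition weakly at $y=T$. Its even reflection is therefore a weak solution of \eqref{TW}, and it is smooth by Lemma~\ref{reg}. Thus $K=V$ on $[0,T]$, and the other identities in \eqref{poh} follow.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

With Theorem~\ref{thm2} in mind, we let the speed vary. An \emph{approximating sequence} is a sequence of minimizers $(T_n,m_n)$ given by Proposition~\ref{attained}, with parameters $c_n,L_n,\eps_n$ and levels $d_n<4\pi$, such that
\[
c_n\to c\in[0,c_h),\qquad L_n\to\infty,\qquad \inf T_n>0 .
\]
We also regard $m_n$ as a periodic map on $S_n=\R\times[0,T_n]$. Constants may depend on the sequence but not on $n$, and we often omit the index.

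\begin{lemma}\label{bubble}
Suppose that $z_n\in S_n$ and $|\nabla m_n(z_n)|\to\infty$. Along a subsequence, there are $z_n'\in S_n$ and $r_n\to0$ such that $|z_n'-z_n|\to0$, $\operatorname{dist}(z_n',\partial S_n)/r_n\to\infty$ and
\[
m_n(z_n'+r_n\,\cdot)\to U\quad\text{in }C^1_{\rm loc}(\R^2).
\]
Here $U$ is a harmonic map of degree $\pm1$ with $\int|U_x|^2=\int|U_y|^2=4\pi$. In particular, $d_n\to4\pi$ along this subsequence.
\end{lemma}

\begin{proof}
Put $\delta_n=|\nabla m_n(z_n)|^{-1/2}$. Let $z_n'$ maximize $(\delta_n-|z-z_n|)^+|\nabla m_n(z)|$ on $S_n$, and let $r_n=|\nabla m_n(z_n')|^{-1}$. The rescaled maps have gradient at most $2$ within a distance from the origin that tends to infinity. Since $T_n/r_n\to\infty$, the rescaled strips subconverge to a set $P$ which is the plane or a half plane.

By $W^{2,p}$ estimates, the rescaled maps subconverge in $C^1_{\rm loc}$, up to the boundary, to a harmonic map $U$ on $P$. It satisfies $|\nabla U|\le2$, $|\nabla U(0)|=1$ and, by \eqref{poh},
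\begin{equation}\label{Uy}
\int_P|U_y|^2\le\liminf d_n\le4\pi .
\end{equation}
Stability gives $\int|\nabla\xi|^2-|\nabla U|^2|\xi|^2\ge0$ for tangent test fields supported in the interior of $P$. If $P$ is a half plane, then $U_y=0$ or $U=\n$ on $\partial P$. In these cases we extend $U$ to a harmonic map on $\R^2$, by even reflection or by Lemma~\ref{reg}(ii). Either extension makes $q(U)$ odd across $\partial P$.

The Hopf differential $|U_x|^2-|U_y|^2-2iU_x\cdot U_y$ is bounded and holomorphic, so it is a constant $\mu$. Since $U_y$ is Lipschitz and belongs to $L^2$, it tends to $0$ at infinity. Hence $\mu\ge0$. Translates of $U$ going vertically to infinity inside $P$ subconverge to a geodesic $u(x)$ of speed $\sqrt\mu$, which is stable in $\R^2$. Testing with $\zeta\nu$, where $\nu$ is a unit normal to the plane of the geodesic, gives $\int|\nabla\zeta|^2\ge\mu\int\zeta^2$ for all $\zeta\in C_c^\infty(\R^2)$. Therefore $\mu=0$.

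Thus $|U_x|=|U_y|$, and Lemma~\ref{spheres} gives
\[
0<\int_{\R^2}|U_y|^2=\Bigl|\int_{\R^2} q(U)\Bigr|=4\pi|\deg U| .
\]
This excludes the half plane. By \eqref{Uy}, $|\deg U|=1$.
\end{proof}

We call $z\in S_n$ a \emph{bad point} if $g_2(v_n(z))\le c_n^2$, where $v_n$ is the third component of $m_n$. At a bad point $v_n\neq h$, because $g_2(h)=c_h^2$.

\begin{lemma}\label{bad}
There are $R\ge1$ and $\delta>0$ such that, for large $n$, every bad point $z$ satisfies
\[
\int_{B_R(z)\cap S_n}|\partial_ym_n|^2\ge\delta .
\]
\end{lemma}

\begin{proof}
Otherwise, along a subsequence there are bad points $z_n$ for which this integral tends to $0$ for every $R$. By Lemma~\ref{bubble}, $\nabla m_n$ is bounded on $B_R(z_n)\cap S_n$ for every $R$. So $m_n(z_n+\cdot)$ subconverges in $C^1_{\rm loc}$, up to the boundary, to a solution $u=u(x)$ of \eqref{TW} with $g_2(u_3(0))\le c^2$.

If the heights of the $z_n$ stay bounded along a subsequence, the Dirichlet condition gives $u\equiv\n$, which is impossible. If they tend to infinity, then $u$ is stable in a lower half plane. Lemmas~\ref{oneD} and~\ref{band} then give $g_2(u_3)>c^2$, again a contradiction.
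\end{proof}

We call $[a,b]\subset[0,T]$ a \emph{good interval} if $g_2(v)\ge c^2$ on $\T\times[a,b]$. Here and below, $c$ stands for $c_n$ when the index is omitted.

The set $\{g_2\ge0\}$ is compact in $(-1,1)$. Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near this set, and define the smooth field
\[
(k_1,k_2)=\chi(v)\nabla\theta\quad\text{on }\overline{\Sigma_T}.
\]
It equals $\nabla\theta$ over good intervals, and it satisfies
\begin{equation}\label{curl}
|k_1|\le C|m_x|,\qquad|k_2|\le C|m_y|,\qquad\partial_yk_1-\partial_xk_2=\chi'(v)q .
\end{equation}
The function $\chi'(v)$ vanishes except at bad points.

For $1\le D\le L$, let $\bar f(x)=D^{-1}\int_x^{x+D}f$. Then
\[
\|\bar f\|_2\le\|f\|_2,\qquad\|\bar f\|_2\le D^{-1/2}\|f\|_1,\qquad\|\overline{f_x}\|_2\le2D^{-1}\|f\|_2 .
\]
Integrating \eqref{curl} from $y_0$ to $y\ge y_0$, we get
\begin{equation}\label{low}
\|\bar k_1(\cdot,y)\|_2\le Ce(y_0)^{1/2}+\frac CD\int_{y_0}^yK^{1/2}+\|\bar F\|_2,
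\qquad F(x)=\int_{y_0}^y\chi'(v)q\,dy' .
\end{equation}

\begin{lemma}\label{gap}
Let $[a,b]$ be a good interval, let $D=b-a$, and let $w=\frac1{2\pi}\int_{\T}\theta_x\in\Z$ on this interval.\\
(i) There is a constant $N\in2\pi(h-1)w+4\pi\Z$ such that, on $[a,b]$,
\begin{equation}\label{coer}
A=\int_{\T}(v-h)\theta_x+N,\qquad \kappa e\le V+cN-\eps\le Ce .
\end{equation}
If $a=0$, then $N=0$.\\
(ii) If $D\ge1$, then, with averages taken over the length $D\le T\le L$,
\begin{equation}\label{Nbound}
(cN-\eps)D\le C\int_a^bK+CD\max_{a\le y\le b}\|\bar k_1(\cdot,y)\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
(i) The functions $A$ and $\int(v-h)\theta_x$ have the same derivative $\int q\,dx$, and both vanish at $y=0$ if $a=0$. The form of $N$ follows from Lemma~\ref{area}. Moreover,
\begin{equation}\label{form}
e-c\int_{\T}(v-h)\theta_x=\frac12\int_{\T}\phi_x^2+g_0(v)\theta_x^2-2c(v-h)\theta_x+(v-h)^2 .
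\end{equation}
The left side equals $V+cN-\eps$, so Lemma~\ref{band} gives \eqref{coer}.

(ii) Put $\mu^2=\int_a^bK$ and $\beta^2=D\max_{[a,b]}\|\bar k_1\|_2^2$. Let $\zeta(y)\in[0,1]$ vanish outside $(a,b)$, equal $1$ on the middle third, and satisfy $|\zeta'|\le3/D$. Put $X^2=\int\zeta^2e\,dy$.

Lift $\theta$ to $\R\times[a,b]$. The function $\psi=\theta-\bar\theta$ is periodic in $x$, and at each height
\[
\psi_x=\theta_x-\bar k_1,\qquad\|\psi\|_2\le D\|\theta_x\|_2,\qquad\|\psi_y\|_2\le2\|\theta_y\|_2 .
\]
By \eqref{polar}, the field with components $j_1=(1-v^2)\theta_x-c(v-h)$ and $j_2=(1-v^2)\theta_y$ is divergence free. Testing with $\zeta^2\psi$ gives
\begin{equation}\label{test1}
\iint\zeta^2j_1\theta_x=\iint\zeta^2j_1\bar k_1-\iint j_2(\zeta^2\psi_y+2\zeta\zeta'\psi)\le C(\beta X+\mu^2+\mu X).
\end{equation}
Testing the second equation in \eqref{polar} with $\zeta^2(v-h)/\cos\phi$ gives
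\begin{equation}\label{test2}
\begin{split}
&\iint\zeta^2\Bigl[\frac{1-hv}{1-v^2}|\nabla\phi|^2+(v-h)^2-v(v-h)\theta_x^2-c(v-h)\theta_x\Bigr]\\
&\qquad=\iint\zeta^2v(v-h)\theta_y^2-2\iint\zeta\zeta'\phi_y\frac{v-h}{\cos\phi}\le C(\mu^2+\mu X).
\end{split}
\end{equation}
The left sides of \eqref{test1} and \eqref{test2} add up to
\[
\iint\zeta^2\Bigl[\frac{1-hv}{1-v^2}|\nabla\phi|^2+g_1(v)\theta_x^2-2c(v-h)\theta_x+(v-h)^2\Bigr].
\]
By Lemma~\ref{band}, this is at least $X^2/C$. Hence $X^2\le C(\mu^2+\beta^2)$. On the other hand, $V=K\ge0$ and \eqref{coer} give $cN-\eps\le Ce$. Integrating over the middle third, we get $(cN-\eps)D\le CX^2$.
\end{proof}

\begin{proposition}\label{energy}
Every approximating sequence satisfies $\sup_n\E_n(T_n)<\infty$.
\end{proposition}

\begin{proof}
Among the heights of bad points, choose a maximal family $\{y_i\}$ with mutual distances at least $2R$. For large $n$, Lemma~\ref{bad} and \eqref{poh} show that it has at most $4\pi/\delta$ elements. The points $y_i\pm2R$ cut $[0,T]$ into at most $8\pi/\delta+1$ intervals, each of which has length at most $4R$ or is good. Since $\E(0)=0$, it suffices to prove for each such interval $[a,b]$ that
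\[
\E(b)\le C\Lambda^2,\qquad\text{where }\Lambda=1+\E(a).
\]

\noindent Case 1: $b-a\le4R$. By \eqref{gron} and \eqref{poh}, $\E'\le2K+\E$ and $\int_0^T2K<4\pi$. Hence $\E(b)\le\exp(4R)(\E(a)+4\pi)$.

\noindent Case 2: $[a,b]$ is good and $D=b-a>4R$. There is $y_0\in[(a-D)^+,a]$ with $e(y_0)\le\Lambda/D$. Indeed, take $y_0=0$ if $a\le D$, and use the mean value of $e$ on $[a-D,a]$ otherwise.

Let $y\in[a,b]$. Then $y-y_0\le2D$, so $\int_{y_0}^yK^{1/2}\le CD^{1/2}$. The function $F$ in \eqref{low} satisfies $\|F\|_1\le C\E(a)$, because $\chi'(v)=0$ over $[a,b]$. Thus \eqref{low} gives
\[
\|\bar k_1(\cdot,y)\|_2\le C\Lambda D^{-1/2}.
\]
By \eqref{Nbound},
\begin{equation}\label{ND}
(cN-\eps)D\le C\Lambda^2 .
\end{equation}
Integrating \eqref{coer}, we conclude that $\kappa\int_a^be\le2\pi+C\Lambda^2$.
\end{proof}

Note that the proof of \eqref{ND} applies to every good interval of length at least $1$.

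\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $c\in(0,c_h)$ and let $L_n\to\infty$. Let $\eps_n\to0$ and $(T_n,m_n)$ be given by Proposition~\ref{attained}, so that $d_n\le d_*<4\pi$.

\textbf{Step 1}: \emph{The heights $T_n$ are bounded away from zero.}

Suppose that $T_n\to0$ along a subsequence. By \eqref{gron}, $\limsup|A_n(T_n)|\le d_*$. The loop $\gamma_n=m_n(\cdot,T_n)$ satisfies
\[
e_n(T_n)\le cA_n(T_n)\le C,\qquad\|\gamma_n-\n\|_2^2\le4\pi T_n .
\]
By \eqref{GN}, $\gamma_n\to\n$ uniformly. So for large $n$ its winding number is zero, and $\int(v-h)\theta_x\to0$ on this loop. By Lemma~\ref{area}, this integral is congruent to $A_n(T_n)$ modulo $4\pi$. Since $d_*<4\pi$, the two are equal for large $n$. Now \eqref{form} and Lemma~\ref{band} give $V_n(T_n)\ge\eps_n>0$, contradicting admissibility.

Thus $(T_n,m_n)$ is an approximating sequence. Lemma~\ref{bubble}, the bound $d_n\le d_*$ and Proposition~\ref{energy} give
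\begin{equation}\label{bounds}
\|\nabla m_n\|_{L^\infty}+\E_n(T_n)\le C .
\end{equation}

\textbf{Step 2}: \emph{There is a bad point at a bounded distance from $\{y=T_n\}$.}

Bad points exist. Otherwise $[0,T_n]$ would be good with $N=0$, and \eqref{coer} would give $V_n(T_n)\ge\eps_n$. Let $(x_n,a_n)$ be a bad point of greatest height, and suppose that $D_n=T_n-a_n\to\infty$ along a subsequence.

The interval $[a_n,T_n]$ is good; let $N_n$ and $w_n$ be its constants. Since $V_n(T_n)=0$, \eqref{coer}, \eqref{ND} and \eqref{bounds} give
\[
0\le cN_n-\eps_n\le C/D_n .
\]
Hence $N_n>0$ and $N_n\to0$. However, \eqref{curl} and \eqref{bounds} show that $2\pi w_n=\int_{\Sigma_{T_n}}\chi'(v)q$ is bounded. So the $N_n$ lie in a finite union of cosets of $4\pi\Z$, which is a contradiction.

\textbf{Step 3}: \emph{Passage to the limit.}

Define maps on $\R^2$ by
\begin{equation}\label{tilde}
\tilde m_n(x,y)=m_n\bigl(x+x_n,(T_n-|y|)^+\bigr).
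\end{equation}
They are even in $y$ and uniformly Lipschitz. They solve \eqref{TW} in the sense of distributions, up to a measure on each of the lines $|y|=T_n$. By \eqref{poh}, the density of this measure has $L^2$ norm $\sqrt{2\eps_n}\to0$ over one period.

Along a subsequence, $T_n\to T_\infty\in(0,\infty]$, and $\tilde m_n$ converges to a map $m_c$, locally uniformly in $\R^2$ and in $C^1_{\rm loc}(\{|y|\ne T_\infty\})$. By dominated convergence, $m_c$ is a weak solution of \eqref{TW} in $\R^2$. By Lemma~\ref{reg}, it is analytic. It is even in $y$, and Fatou's lemma gives
\begin{equation}\label{fatou}
E(m_c)\le2\liminf\E_n(T_n)<\infty,\qquad\int_{\R^2}|\partial_ym_c|^2\le2d_*<8\pi .
\end{equation}
By Step 2, there is a point at which the third component of $m_c$ satisfies $g_2(v)\le c^2$, and hence $v\ne h$. A constant map of finite energy has $v=h$, so $m_c$ is not constant.
\end{proof}

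A nonconstant analytic map cannot equal $\n$ on a half plane. Hence $T_\infty=\infty$, and $\tilde m_n\to m_c$ in $C^1_{\rm loc}(\R^2)$.

\section{Proof of Theorem~\ref{thm2}}

Let $c_j\to0$. It suffices to prove both assertions along a subsequence. For each $j$, choose a term $(T_j,m_j)$ far out in the sequence that defines $m_{c_j}$. Let $\tilde m_j$ be the map \eqref{tilde}, and let $p_j=(0,a_j-T_j)$ be the bad point found in Step 2 above, in the coordinates of \eqref{tilde}. We can arrange that
\begin{equation}\label{diag}
L_j\ge j,\quad a_j\ge2j,\quad
\|\tilde m_j-m_{c_j}\|_{C^1(B_j(p_j))}\le\frac1j,\quad
E(m_{c_j})\le2\E_j(T_j)+\frac1j .
\end{equation}
This is an approximating sequence with limit speed $0$. By Proposition~\ref{energy}, $\E_j(T_j)\le C$.

\textbf{Step 1}: \emph{A bubble forms.}

Suppose that $\nabla\tilde m_j$ is bounded on $B_\rho(p_j)$ for every $\rho$. Then $\tilde m_j(p_j+\cdot)$ subconverges to a finite energy solution $u$ of \eqref{TW} with $c=0$ and $u_3(0)\ne h$. The tensor
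\[
\partial_iu\cdot\partial_ku-\tfrac12\bigl(|\nabla u|^2+(u_3-h)^2\bigr)\delta_{ik}
\]
is integrable and divergence free, so the integral of its trace vanishes. This gives $\int(u_3-h)^2=0$, a contradiction.

By evenness, the gradient therefore blows up, along a subsequence, at points of the lower half plane at a bounded distance from $p_j$. Lemma~\ref{bubble} and \eqref{diag} now prove (ii). The bubble and its mirror image give $\liminf E(m_{c_j})\ge8\pi$.

\textbf{Step 2}: \emph{Reduction to one good interval.}

We return to the cylinder. Let $z_j'$ be the center of the bubble and let $\eta_j\to\infty$ be its height. Since $d_j<4\pi$,
\begin{equation}\label{rest}
\int_{\Sigma_{T_j}\setminus B_1(z_j')}|\partial_ym_j|^2\to0 .
\end{equation}
By Lemma~\ref{bad}, for large $j$ all bad points lie in $B_\rho(z_j')$, where $\rho=R+1$. We omit the index $j$ from now on. By \eqref{poh},
\[
\E(T)=d+\int_0^T(cA-\eps)\,dy .
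\]
In view of \eqref{diag}, it remains to show that the integral is at most $o(1)$.

The interval $[0,\eta-\rho]$ is good with $N=0$. On it, \eqref{coer} gives $|A|\le Ce$ and $\kappa e\le K$. So \eqref{rest} yields
\begin{equation}\label{bottom}
\E(\eta-\rho)\to0,\qquad\int_0^{\eta-\rho}|A|\to0 .
\end{equation}
We also have $|A|\le\E(T)\le C$ and $c\to0$. This finishes the proof if $T-\eta$ stays bounded. We may therefore assume that $D=T-\eta-\rho\to\infty$. Let $N$ and $w$ be the constants of the good interval $[\eta+\rho,T]$. On it $|A-N|\le Ce$, so
\begin{equation}\label{top}
\int_0^T(cA-\eps)\,dy\le o(1)+(cN-\eps)D .
\end{equation}

\textbf{Step 3}: \emph{We have $(cN-\eps)D\le o(1)$.}

By \eqref{rest} and Lemma~\ref{bubble}, $m(z'+\cdot)$ subconverges in $C^1_{\rm loc}(\R^2\setminus\overline{B_1})$. The limit has finite energy and vanishing $y$-derivative, so it is constant. Hence the circulation of $(k_1,k_2)$ around $\partial B_{2\rho}(z')$ tends to $0$. By \eqref{curl}, this circulation equals, up to sign, $\int_{\Sigma_T}\chi'(v)q=2\pi w$. Thus $w=0$ for large $j$.

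By \eqref{bottom}, there is $y_0\in[(\eta-\rho-D)^+,\eta-\rho]$ with $e(y_0)=o(1/D)$. Apply \eqref{low} with this $y_0$ and with $y\in[\eta+\rho,T]$. By \eqref{rest},
\[
\int_{y_0}^yK^{1/2}\le C+o(D^{1/2}).
\]
The function $F$ is supported in an interval of length $2\rho$, with $\|F\|_1\le C$ and $\int F=2\pi w=0$. So $|\bar F|\le C/D$, and $\bar F$ vanishes outside a set of measure $4\rho$. Altogether,
\[
D\max_{\eta+\rho\le y\le T}\|\bar k_1(\cdot,y)\|_2^2\to0 .
\]
Now \eqref{Nbound} and \eqref{rest} give $(cN-\eps)D\le o(1)$. By \eqref{top}, $\limsup\E_j(T_j)\le4\pi$. Together with \eqref{diag} and Step 1, this proves (i). \qed

\end{document}
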